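\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\bs}{\mathbf s}
\newcommand{\PP}{\mathbb P}

\title{Pinned configuration sets with nonempty interior at the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Phi(x,y)$, $x,y\in\R^d$, be a smooth real function with nonvanishing rotational curvature whose cinematic form has rank at least $\ell\geq1$. We prove that if $A,B$ are compact, $\dim_HA>d-\ell/2$ and $\dim_HA+\dim_HB>d+1$, then $\{\Phi(x,y):x\in A\}$ has nonempty interior for some $y\in B$. The Fourier integral operator method requires the sum to exceed $d+2$. In particular, every compact set in $\R^d$ of dimension greater than $(d+1)/2$ has a pinned distance set containing an interval. We show that $(d+1)/2$ is the exact threshold for every $d\geq2$.
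\end{abstract}

\maketitle

\section{Introduction}

\subsection{Pinned $2$-point configuration sets}
Let $d\geq2$, let $X,Y\subset\R^d$ be open, and let $\Phi:X\times Y\to\R$ be smooth. For compact $A\subset X$ and $y\in Y$, put
\[
\Delta_\Phi^y(A)=\{\Phi(x,y):x\in A\}.
\]
We ask when one of these sets, with $y$ in a compact set $B\subset Y$, contains an interval. Throughout we assume the rotational curvature condition
\begin{equation}\label{rot}
\det\begin{bmatrix}0&D_x\Phi\\ D_y\Phi^T&D_yD_x\Phi\end{bmatrix}\neq0 .
\end{equation}
The associated generalized Radon transforms then gain $(d-1)/2$ derivatives, the largest possible amount. In this case the main theorem of Greenleaf, Palsson, Pham and Psaromiligkos \cite[Theorem 1.1]{GPPP} gives a pin $y\in B$ for which $\Delta^y_\Phi(A)$ has positive measure if $\dim_HA+\dim_HB>d+1$, and nonempty interior if $\dim_HA+\dim_HB>d+2$; see also \cite{PS,PP}. The first of these numbers is also the threshold of Greenleaf, Iosevich and Taylor \cite{GIT} for unpinned interior.

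We show that curvature in the level parameter closes the gap. Fix $(x,y)$ and let $t=\Phi(x,y)$. By \eqref{rot}, there is a unique curve $y(t')$ through $y$ such that the hypersurfaces $\{\Phi(\cdot,y(t'))=t'\}$ all pass through $x$ with the same tangent plane. The \emph{cinematic form} at $(x,y)$ is the $t'$-derivative of their second fundamental forms at $x$. Rank $d-1$ is Sogge's cinematic curvature condition \cite{Sog}.

Our main result is the following.

\begin{theorem}\label{main}
Suppose that \eqref{rot} holds and that the cinematic form has rank at least $\ell\geq1$ everywhere. If $A\subset X$ and $B\subset Y$ are compact and
\[
\dim_HA>d-\frac\ell2,\qquad \dim_HA+\dim_HB>d+1,
\]
then $\Delta^y_\Phi(A)$ has nonempty interior for some $y\in B$.
\end{theorem}

\begin{remark}
Some hypothesis beyond \eqref{rot} is necessary. For $\Phi(x,y)=x\cdot y$ the cinematic form vanishes, and the examples of Hong, Liang and Shen \cite[Theorem 1.4]{HLS} show that $d+2$ cannot be lowered when $d\geq3$. We do not treat vector-valued $\Phi$, and we do not determine the threshold when $\dim_HA\leq d-\ell/2$.
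\end{remark}

\subsection{Pinned distance sets}
Write $\Delta^y(A)=\{|x-y|:x\in A\}$. Mattila and Sj\"olin \cite{MS} proved that the full distance set of $A$ has interior points if $\dim_HA>(d+1)/2$. For a pinned distance set with $y\in A$, Peres and Schlag \cite{PS} obtained the threshold $(d+2)/2$. Borges, Foster, Ou and Palsson \cite{BFOP} lowered it to $7/4$ for $d=2$ and $12/5$ for $d=3$. For $d\geq4$, Borges, Ou and Pasquariello obtained $\frac d2+\frac34+\frac3{4(2d-1)}$; see \cite[Section 1.1]{GPPP}. The next two statements settle this problem.

\begin{corollary}\label{dist}
If $A\subset\R^d$ is compact and $\dim_HA>\frac{d+1}2$, then
\[
\dim_H\{y\in\R^d:\Delta^y(A)\text{ has empty interior}\}\leq d+1-\dim_HA .
\]
In particular, $\Delta^y(A)$ contains an interval for some $y\in A$. The same holds for every norm whose unit sphere is smooth and has positive curvature.
\end{corollary}

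\begin{theorem}\label{sharp}
Let $d\geq2$ and consider the Euclidean distance.
\begin{itemize}
\item[(i)] If $1<s_1,s_2<d$ and $s_1+s_2=d+1$, there are disjoint compact sets with $\dim_HA\geq s_1$ and $\dim_HB\geq s_2$ such that $\Delta^y(A)$ has empty interior for every $y\in B$.
\item[(ii)] There is a compact set $A\subset\R^d$ of dimension $\frac{d+1}2$ such that $\Delta^y(A)$ has empty interior for every $y\in A$.
\end{itemize}
\end{theorem}

Thus the threshold for pinned interior is not the exponent $d/2$ of Falconer's conjecture \cite{Fal}, a proof of which was recently released by OpenAI \cite{OAI}.

\subsection{A further example}
The corresponding statement in \cite{GPPP} has $d+3$ in place of $d+2$.

\begin{corollary}[Pinned point-to-sphere distances]\label{sph}
Let $A\subset\R^d\times(0,\infty)$ and $B\subset\R^d$ be compact, with $a\neq y$ for $(a,r)\in A$, $y\in B$. If $\dim_HA>\frac{d+3}2$ and $\dim_HA+\dim_HB>d+2$, then $\{||a-y|-r|:(a,r)\in A\}$ has nonempty interior for some $y\in B$.
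\end{corollary}

\subsection{Method and related work}
If Theorem \ref{main} failed, there would be a large family of level sets missing $A$. We follow a weighted count of approximate incidences through all scales, discard the places where it concentrates, and show that it stays bounded below.

Several ideas come from earlier work. Discarding heavy pieces goes back to Guth, Iosevich, Ou and Wang \cite{GIOW}, and to Liu \cite{Liu} in multiscale form. We use the high--low method \cite{GSW,FR}, and Lipschitz branching functions on phase space as in Cohen, Pohoata and Zakharov \cite{CPZ}. In Lemma \ref{transport} an interval of scales is shortened from both ends, as in \cite{OAI} and its exposition \cite{ILLLR}. The one deep theorem we invoke is the Furstenberg set estimate of Ren and Wang \cite{RW}. On the incidence side, the closest result we know is Xie's planar estimate for circular Furstenberg sets \cite{Xie}, which concerns dimension rather than interior; see also \cite{CSWZ} for fractal restricted projections.

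Section \ref{back} collects background. Sections \ref{prof} and \ref{low} study branching profiles of incidence measures. Section \ref{canc} deduces a cancellation estimate, and Section \ref{pin} proves Theorem \ref{main} and its corollaries. The examples are in Section \ref{ex}.

\section{Background on incidences and dimensions of sets}\label{back}

\subsection{Three estimates}
We use Frostman measures and the energies $I_s$ as in \cite{Mat}. A nonempty family $P$ of $\delta$-cubes is a $(\delta,s,C)$-set if each ball of radius $r\geq\delta$ meets at most $Cr^s\#P$ of them.

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{RW}
Given $0<s\leq1$, $0<t\leq2$ and $\e>0$, there is $\eta>0$ such that the following holds for small $\delta$. Let $P$ be a $(\delta,t,\delta^{-\eta})$-set of squares in $[0,1]^2$. Suppose that each is met by a family of dyadic $\delta$-tubes whose slopes form a $(\delta,s,\delta^{-\eta})$-set in $[-1,1]$. Then there are at least $\delta^{-s-\min\{t,(s+t)/2,1\}+\e}$ tubes in all.
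\end{theorem}

\begin{lemma}\label{L2}
Let $\mu,\nu$ be finite measures with compact support in $X,Y$. Suppose that $I_{s_1}(\mu)<\infty$, $\nu(B(y,r))\lesssim r^{s_2}$, $s_1<d$ and $s_1+s_2>d+1$. Summing over the cubes $R$ of a grid of small side $r$, we have
\[
\sum_R\int\|\Phi(\cdot,y)_*(\mu|_R)\|_{L^2}^2\,d\nu(y)\lesssim r^{s_1-1}.
\]
\end{lemma}

\begin{proof}
The proof of \cite[Proposition 3.1]{GPPP} gives $\int\|\Phi(\cdot,y)_*\mu\|_2^2\,d\nu\lesssim I_{s_1}(\mu)$. The constant depends on $\Phi$ only through finitely many derivatives and the determinant \eqref{rot}. Let $x_R\in R$ and $\rho=Cr$. If $C$ is large, the functions
\[
\Phi(x_R,y)+\rho^{-1}[\Phi(x_R+\rho x,y)-\Phi(x_R,y)]
\]
satisfy these bounds uniformly for $x$ near $(R-x_R)/\rho$. By rescaling, the term indexed by $R$ is $\lesssim r^{s_1-1}I_{s_1}(\mu|_R)$.
\end{proof}

The next lemma is a form of the high--low inequality. From now on $n=d-1$.

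\begin{lemma}\label{HL}
Let $\nu_1,\nu_2$ be finite measures on a fixed ball of $\R^n\times\R$. If $0<\rho<1$ and $|\widehat k(\zeta)|\leq\min\{|\rho\zeta|^n,|\rho\zeta|^{-n-2}\}$, then
\[
\Big|\iint k(V-V_0-M\cdot U)\,d\nu_1(U,V)\,d\nu_2(M,V_0)\Big|\lesssim\rho^{-1-n/2}\|\nu_1\|\,\|\nu_2\|,
\]
where $\|\nu\|^2$ is the sum of the squared masses of the $\rho$-cubes.
\end{lemma}

\begin{proof}
Let $k_R$ be the part of $k$ with $|\zeta|\sim R$, let $R'=\max(R,1/\rho)$, and let $G(M,V_0)$ be the $\nu_1$-integral formed with $k_R$. Plancherel in $V_0$ and the substitution $M\mapsto\zeta M$ give
\[
\int_{|M|\lesssim1}|G|^2\lesssim\|\widehat k_R\|_\infty^2R^{-n}\int_{|\xi|\lesssim R'}|\widehat\nu_1|^2\lesssim\|\widehat k_R\|_\infty^2R^{-n}R'^{\,n+1}\|\nu_1\|^2 .
\]
Each derivative of $G$ costs a factor $R'$. Sobolev's inequality on $1/R'$-cubes therefore gives $\int|G|\,d\nu_2\lesssim\|\widehat k_R\|_\infty R^{-n/2}R'^{\,n+1}\|\nu_1\|\|\nu_2\|$. Sum over dyadic $R$.
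\end{proof}

\subsection{Graph coordinates}
Under the hypotheses of Theorem \ref{main}, we can fix exponents with
\begin{equation}\label{exps}
0<\tau\leq\ell/2,\qquad n-\tau<\sigma<\sigma',\qquad 1+\sigma'<\dim_HA,\qquad1+\tau<\dim_HB .
\end{equation}
We may replace $A$ and $B$ by subsets of arbitrarily small diameter for which \eqref{exps} still holds. After a rotation, write $x=(u,h)\in\R^n\times\R$ and $z=(y,t)$, and solve $\Phi(x,y)=t$ as $h=f(u,z)$. Here $u$ and $z$ range over small balls, and $|\partial_tf|\sim1$.

By \eqref{rot}, for each $u$ the map $z\mapsto(f,\nabla_uf,t)$ is a coordinate system. In these coordinates $\mathbf C=\partial_t\nabla_u^2f$ is a nonzero multiple of the cinematic form, so its $\ell$ largest singular values are $\sim1$. For $\phi=f(\cdot,z)-f(\cdot,z')$ and every $u$, we have
\begin{gather}
\|\phi\|_{C^3}\lesssim|z-z'|\sim|\phi(u)|+|\nabla\phi(u)|+|t-t'|,\label{jet}\\
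\nabla^2\phi(u)=(t-t')\mathbf C(u,z')+O\big(|\phi(u)|+|\nabla\phi(u)|+|z-z'|^2\big).\label{hess}
\end{gather}

\section{Branching profiles}\label{prof}

A \emph{type} is a vector $\bs=(v,\alpha,\beta,\gamma)$ with
\[
v,\alpha,\beta\geq0,\qquad|\alpha-\beta|\leq v,\qquad\beta\leq v+\gamma .
\]
A \emph{cell} of type $\bs$ at scale $\delta$ is a set of pairs $(u,z)$ specified by a grid cube of side $\delta^v$ containing $u$, with center $u_0$, and by grid cubes of sides $\delta^\alpha,\delta^\beta,\delta^\gamma$ containing $f(u_0,z)$, $\nabla_uf(u_0,z)$, $t$. By \eqref{jet} and Taylor's theorem, replacing $u_0$ by another point of the cube changes cells only by bounded factors.

A \emph{configuration} is a sequence of scales $\delta\to0$ with probability measures $\PP$ on pairs $(u,z)$. It has \emph{profile} $W$ if, for every $\bs$, each cell has mass at most $\delta^{W(\bs)-o(1)}$ and $\PP$ is carried by $\delta^{-W(\bs)-o(1)}$ cells. Every configuration has a subsequence that acquires a profile after conditioning on sets of mass $\delta^{o(1)}$. To see this, pigeonhole the cell masses over a slowly refining net of types and apply Arzel\`a--Ascoli.

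The number $W(\bs)$ is the limit of the Shannon entropy of the cells divided by $\log(1/\delta)$. Hence $W$ is nondecreasing, has slopes at most $n,1,n,1$, and does not depend on $\gamma$ when $\gamma\leq0$. It is also \emph{submodular}: an increment in some coordinates can only decrease when the other coordinates are raised, provided that all four vectors are types. By Markov's inequality, conditioning on a typical cell of type $\bs$ gives the finer types the profile $W-W(\bs)$. We call this \emph{zooming}.

A \emph{tile} is a type with $\alpha=\beta+v$ and $\gamma=\beta-v$, where $\beta,v>0$. Put
\[
T(\beta,v)=W(v,\beta+v,\beta,\beta-v),\qquad F(v)=W(v,1,1,1)-W(0,1,1,1).
\]
In the plane of tiles, $\gamma$-\emph{lines}, $\alpha$-\emph{lines} and \emph{vertical lines} are the lines on which $\gamma$, $\alpha$ and $\beta$, respectively, are constant. We think of $v$ as time.

\begin{lemma}\label{diff}
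At almost every tile, $W$ is differentiable relative to the cone of types. Write its gradient as $(a,1-q,b,p)$. Then $p$ is nonincreasing in time along $\gamma$-lines, $a$ is nonincreasing in $\beta$ for fixed $v$, and $a\geq F'(v)$ where $\alpha<1$. Moreover, as distributions in $(\beta,v)$,
\begin{equation}\label{source}
(\partial_v-\partial_\beta)q\leq-\partial_\beta a .
\end{equation}
\end{lemma}

\begin{proof}
For almost every $\gamma$, the derivative $\partial_\gamma W(\mathbf r,\gamma)$ exists for all rational $\mathbf r=(v,\alpha,\beta)$ with $(\mathbf r,\gamma)$ interior to the cone. It is nonincreasing in $\mathbf r$. Along a $\gamma$-line, all three coordinates of $\mathbf r$ strictly increase. So the limits of this derivative from above and from below agree at all but countably many tiles of the line; call the common value $p$. By submodularity, the $\gamma$-increments of $W$ within distance $\xi$ of such a tile equal $p\,\Delta\gamma+o(\xi)$.

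The same argument applies to $v$-increments, since $\alpha,\beta,\gamma$ strictly increase with $\beta$ when $v$ is fixed. Any nearby type is joined to a tile by raising $\gamma$, lowering $v$ and lowering $\gamma$. As $T$ is differentiable almost everywhere, so is $W$. The monotonicity statements follow from submodularity.

For \eqref{source}, let $\bs$ be a tile, $\bs'=\bs+\xi(1,0,-1,-2)$ and $\mathbf j=\bs+\xi(1,0,0,0)$. Let $D$ and $D^*$ be the backward differences with steps $\xi'(0,1,0,0)$ and $\xi'(0,1,1,1)$. Submodularity gives
\[
DW(\bs')-DW(\bs)\geq DW(\mathbf j)-DW(\bs)\geq D^*W(\mathbf j)-D^*W(\bs).
\]
Divide by $\xi\xi'$, and let first $\xi'$ and then $\xi$ tend to zero.
\end{proof}

Put $\Psi(a,x)=\min\{\lceil a\rceil,a+x\}$. For $x\geq0$ this is at least $a$, nondecreasing in both variables, and left continuous in $a$.

\begin{lemma}\label{local}
At a tile as in Lemma \ref{diff} with $\gamma\neq0$, put $\bar a=a-(n-\ell)$. Then
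\[
p>0\ \Longrightarrow\ b\geq\Psi(\bar a,p),\qquad q>0\ \Longrightarrow\ \ell-b\geq\Psi(\bar a,q).
\]
\end{lemma}

\begin{proof}
\emph{The planar case.} Consider bounded real variables with $V=V_0+MU$. Cells prescribe $U,M,V$ with exponents $v,\beta,\alpha$, where $\alpha\leq v+\beta$; as above, $V$ is evaluated at the center of the $U$-interval. Suppose that a configuration has profile $a_1v+b_1\beta+e_1\alpha$ with $a_1,b_1>0$. The points $(U,V)$ of typical mass form a $(\delta,a_1+e_1,\delta^{-o(1)})$-set. The slopes through each contain a $(\delta,b_1,\delta^{-o(1)})$-set, and there are $\delta^{-b_1-e_1-o(1)}$ tubes. Theorem \ref{RW} gives $e_1\geq\min\{a_1+e_1,(a_1+b_1+e_1)/2,1\}$, that is,
\begin{equation}\label{planar}
e_1\geq\min\{1,a_1+b_1\}.
\end{equation}

\emph{Two models.} Suppose $p>0$, so that $\gamma>0$. Zoom into a cell of the given tile, subtract $f(\cdot,z')$ for a fixed $z'$ in the cell, and rescale. Let $U,N,M$ be the rescaled $u$, $t$ and gradient. By \eqref{jet} and \eqref{hess},
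\[
M=M_0+N\mathbf CU+O(\delta^v+\delta^\gamma).
\]
Restrict to windows of exponents of length $\xi\to0$ and pass to a diagonal sequence. We get a configuration for the exact relation $M=M_0+N\mathbf CU$ with profile $av+p\gamma+b\beta$, where $\beta\leq v+\gamma$. Rotating $U$ and $M$, we may take $\mathbf C$ diagonal with its first $\ell$ entries $\sim1$.

If $q>0$, raise $\gamma$ by $\xi$ before zooming. The quadratic Taylor term is then $O(\delta^{\alpha+\xi})$. We get a configuration for $V=V_0+M\cdot U$ with profile $av+b\beta+(1-q)\alpha$, where $\alpha\leq v+\beta$.

\emph{Reduction to the planar case.} In either model, allow separate exponents $v_i,\beta_i$ for the coordinates of $U,M$, subject to $\beta_i\leq v_i+\gamma$ or $\alpha\leq v_i+\beta_i$, respectively. Pass to a profile for these types. Consider increments in the exponents of one of the two factors of the product. They lie between their values when all other exponents are $0$ and when all are $1$. These two values agree for the full increment from $0$ to $1$, by linearity, and hence agree for every increment. So the profile is $G_1(\vec v)+G_2(\vec\beta)$ plus $p\gamma$ or $(1-q)\alpha$, where $G_1,G_2$ have slopes $a,b$ on the diagonal.

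Fix $\xi>0$ and average along generic lines parallel and close to the diagonals. In the first model this yields points of differentiability, with gradients $(a_i)$ and $(b_i)$, such that
\[
\beta_i=v_i+\gamma\text{ for all }i,\qquad\textstyle\sum a_i\geq a-\xi,\qquad\sum b_i\leq b+\xi .
\]
Zooming in the variables $U_i,N,M_i$ gives a planar configuration. By \eqref{planar}, $b_i\geq\min\{1,a_i+p\}$ whenever $i\leq\ell$ and $a_i>0$. Since $a_i\leq1$, summation gives $b+\xi\geq\Psi(\bar a-\xi,p)$.

In the second model, choose the points so that $v_i+\beta_i=\alpha$ for all $i$, $\sum a_i\geq a-\xi$ and $\sum b_i\geq b-\xi$. Zoom in $U_i,M_i,V$, after raising the other $v_k$ by the length of the window so that the other products are negligible. By \eqref{planar}, $1-b_i\geq\min\{1,a_i+q\}$ whenever $a_i>0$. Hence $n-b+\xi\geq\Psi(a-\xi,q)$. Let $\xi\to0$ in both inequalities.
\end{proof}

\section{Lower bounds for profiles}\label{low}

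\begin{proposition}\label{lower}
Suppose that a profile satisfies, for $0\leq\beta,v\leq1$ and some small $\theta>0$,
\begin{equation}\label{frost}
W(0,\beta,\beta,\beta)\geq(1+\tau)\beta-2n\theta,\qquad F(v)\geq\sigma v-2n\theta .
\end{equation}
Then, with $C=C(n,\tau,\sigma)$, on the tiles with $\alpha\leq1$ we have
\begin{align}
T&\geq F(v)+\alpha+\tau\beta-C\theta&&\text{everywhere},\label{T1}\\
T&\geq2F(v)+\alpha+\tau\beta-(n-\tau)v-C\theta&&\text{a.e.\ on }\{p>0\}.\label{T2}
\end{align}
\end{proposition}

We deduce this from a lemma on a transport system. Put $\omega=\ell/2-\tau\geq0$. Let $c=2$ if $\ell$ is even and $c=3/2$ if $\ell$ is odd.

\begin{lemma}\label{transport}
On a triangle $\beta,v>0$, $\beta+v<L$, let $H,b,p,q$ and $a_0=a_0(v)$ be bounded functions with $0\leq p,q\leq1$, and let $m\leq q$ be a signed measure. Let $g$ be Lipschitz on $[0,L]$. Assume the following.
\begin{itemize}
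\item[(a)] $\partial_\beta H=b-\tau+p-m$, $\partial_vH=-p-m$, and $H=g(\beta)+O(v)$.
\item[(b)] In time, $p$ is nonincreasing along $\gamma$-lines, and $m,q$ are nonincreasing along $\alpha$-lines. Also $p=0$ for $\gamma<0$.
\item[(c)] $p\leq p_0(\gamma)\leq1$ and $q\leq q_0(\alpha)\leq1$, where $g'\geq cp_0$ a.e.\ on $\{p_0>0\}$ and $-g'\geq c(q_0-\omega)$ a.e.\ on $\{q_0>0\}$.
\item[(d)] $b\geq\Psi(a_0,p)$ where $p>0$, and $\ell-b\geq\Psi(a_0,q)$ where $q>0$.
\item[(e)] $E(v):=\int_0^v(a_0-\ell+\tau)\geq\kappa v$ for some $\kappa>0$, and $\{a_0>\ell/2\}$ has right density one at $0$.
\end{itemize}
Then $H\geq\min g$ a.e., and $H\geq\min g+E(v)$ a.e.\ on $\Omega=\{p+q>0\}$.
\end{lemma}

\begin{proof}
The function $H$ has locally bounded variation. By Fubini's theorem we may discard a null set so that the hypotheses can be used along the three lines through each remaining point, and almost every point of these lines remains. All points and lines below are generic in this sense.

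We write points as $(\gamma,\alpha)$. For a segment $\mathcal V$ transverse to the $\alpha$-lines, $m(\mathcal V)$ denotes the integral of $m$ over $\mathcal V$ with respect to $\alpha$. By (b), it can only increase if $\mathcal V$ is replaced by a segment meeting the same $\alpha$-lines earlier.

Put $S=H-E(v)$. By (a),
\begin{equation}\label{dS}
\begin{gathered}
\partial_\gamma S=p-\tfrac12(\ell-a_0-b),\qquad-\partial_\alpha S=m-\omega-\tfrac12(b-a_0),\\
(\partial_\gamma-\partial_\alpha)S=p+m-\omega-(\ell/2-a_0).
\end{gathered}
\end{equation}
Call a $\gamma$-line \emph{live} at a point if $p>0$ there, and an $\alpha$-line live if $q>0$ there. A live line is live at all earlier times. A \emph{move} increases $\gamma$ along a live $\alpha$-line, or decreases $\alpha$ along a live $\gamma$-line. Moves stay in $\Omega$. The \emph{cost} of a move is the increase of $S$. By (d), it is at most the integral of $p$ in the first case and of $m-\omega\leq q-\omega$ in the second.

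We claim that
\begin{equation}\label{claim}
S(\gamma,\alpha)\geq\min_{[\gamma,\alpha]}g\qquad\text{on }\Omega\cap\{\gamma>0\}.
\end{equation}
This implies the lemma. Indeed, moves in $\{\gamma<0\}$ have nonpositive cost, so $S\geq\min g$ on all of $\Omega$. Since $E\geq0$ and $\partial_vH\geq-p-q$, following vertical lines backwards to $\Omega$ or to $v=0$ gives $H\geq\min g$ off $\Omega$ too.

By (d), $pq=0$ where $a_0>\ell/2$. By (e), the move from a point of $\Omega$ to the line $v=0$ therefore costs at most $o(\alpha-\gamma)$. So for some $R_0>0$,
\begin{equation}\label{ind}
S(\gamma,\alpha)\geq\min_{[\gamma,\alpha]}g-\tfrac\kappa2(\alpha-\gamma)\qquad\text{on }\Omega\cap\{\gamma>0,\ \alpha-\gamma\leq R_0\}.
\end{equation}
By induction, it suffices to show that \eqref{ind} implies \eqref{claim} for $\alpha-\gamma\leq2R_0$.

Suppose that it does not. Let $O$ be an open set of small measure containing $0$, $L$, and all points where $g$ is not differentiable, where the inequalities for $g'$ in (c) fail, or which are not Lebesgue points of $p_0,q_0,a_0$. Put
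\[
J=S-\min_{[\gamma,\alpha]}g+\e(\alpha-\gamma)+4|O\cap[\gamma,\alpha]|+4|O\cap[0,v]| .
\]
If $\e>0$ and $|O|$ are small, the infimum $J_0$ of $J$ on $\Omega\cap\{\gamma>0,\ \alpha-\gamma\leq2R_0\}$ is negative. Let a minimizing sequence converge to $(\gamma_0,\alpha_0)$. Then $v_0=(\alpha_0-\gamma_0)/2>0$. A \emph{near-minimizer} is a far term of any minimizing sequence with this limit. A move changes $J$ by at most its cost minus $\e$ times its length.

\emph{Step 1: both lines are live.} Move from a point where $J<J_0+\xi$. The move must cross a live line of the other family at a distance between $\xi$ and $(2+2/\e)\xi$, since otherwise $J$ would fall below $J_0$. Hence there are near-minimizers at which both lines are live. Moves cost at most $1$ per unit length, so the last two terms of $J$ force $\gamma_0,\alpha_0,v_0\notin O$.

\emph{Step 2: the minimum of $g$ on $[\gamma_0,\alpha_0]$ is not attained in the interior.} Suppose that it is attained at an interior point $\zeta_0$. Take a near-minimizer $(\gamma,\alpha)$ with both lines live, and a generic $\zeta$ very close to $\zeta_0$. The moves to $(\zeta,\alpha)$ and to $(\gamma,\zeta)$ each cost at least a constant $c_1>0$ independent of these approximations. Let $\mathcal V_R$ be the vertical segment from $(\zeta,\zeta)$ to $P_R=(\zeta-R,\zeta+R)$. By (a),
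\begin{equation}\label{vert}
H(P_R)=g(\zeta)-\int_{\mathcal V_R}p\,dv-m(\mathcal V_R).
\end{equation}

Suppose $\zeta<(\gamma+\alpha)/2$. The cost of the first move shows that, for some $R\in[c_1/2,R_0]$, the $\gamma$-line through $P_R$ is live where it crosses that move, and hence at $P_R$. On it, $\partial_\alpha H=\frac12(b-\tau)-m$ and $b-\tau\geq a_0-\tau\geq E'$. Thus
\[
H(P_R)-H(\zeta-R,\zeta)\geq E(R)-E(R/2)-m(\mathcal V_R).
\]
With \eqref{vert} this gives $S(\zeta-R,\zeta)\leq g(\zeta)-E(R)$.

Suppose $\zeta>(\gamma+\alpha)/2$. The cost of the second move gives $m(\mathcal V_{\alpha-\zeta})\geq c_1$. As $m\leq q\leq1$, there is $R\in[c_1/2,R_0]$ with $m(\mathcal V_R)\geq0$ and $q(P_R)>0$. On the $\alpha$-line through $P_R$ we have $\partial_\gamma H=p+\frac12(b-\tau)$ and $b-\tau\leq-E'$. By (b),
\[
H(\zeta,\zeta+R)-H(P_R)\leq\int_{\mathcal V_R}p\,dv-E(R)+E(R/2).
\]
With \eqref{vert} this gives $S(\zeta,\zeta+R)\leq g(\zeta)-E(R)$.

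Both conclusions contradict \eqref{ind}, since $E(R)\geq\kappa R$ and $g(\zeta)$ is arbitrarily close to the minimum of $g$ on $[\gamma,\alpha]$.

\emph{Step 3: moving both ends.} Put $\bar p=p_0(\gamma_0)$ and $\bar q=q_0(\alpha_0)-\omega$. Both are positive, since otherwise a move of length $\xi$ would cost at most $o(\xi)$ and lower $J$ below $J_0$. For small $\xi$, start from a near-minimizer whose errors are $o(\xi)$. We shall increase $\gamma$ by at least $\xi/(c\bar p)$ and decrease $\alpha$ by at least $\xi/(c\bar q)$. By (c) and Step 2, this raises $\min_{[\gamma,\alpha]}g$ by at least $\xi-o(\xi)$. So we have a contradiction if we end in $\Omega$ at total cost at most $\xi+o(\xi)$.

A move of either of these two lengths costs at most $\xi/c+o(\xi)$. After one of them, we can continue at negligible cost to the next live line of the other family, which is within $O(\xi)$ by Step 1, and then make the other. If $\ell$ is even, the total is $\xi+o(\xi)$, as required. From now on $\ell$ is odd and $c=3/2$.

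Suppose $a_0(v_0)>(\ell-1)/2$. Then $a_0>(\ell-1)/2$ along our moves, except for a time $o(\xi)$. At such times, if $p,q>0$, (d) gives $(\ell-1)/2<b<(\ell+1)/2$, and hence
\[
a_0+p\leq b\leq\ell-a_0-q .
\]
Let $M$ be the supremum of $\limsup\max(p,q-\omega)$ over minimizing sequences with limit $(\gamma_0,\alpha_0)$. Along our moves, $\max(p,q-\omega)\leq M+o(1)$ as $\xi\to0$. If $M=0$ the moves cost at most $o(\xi)$. Otherwise start where $q-\omega\geq M-o(1)$ or where $p\geq M-o(1)$, and first move along the corresponding live line. By \eqref{dS}, the cost per unit length is at most
\[
(p-q/2)_+\leq p/2+o(1)\qquad\text{or}\qquad(q-\omega-p/2)_+\leq(q-\omega)_+/2+o(1),
\]
respectively. So the first move costs at most $\xi/3+o(\xi)$, and the second at most $2\xi/3+o(\xi)$.

Finally, suppose $a_0(v_0)\leq(\ell-1)/2$. Start at $(\gamma,\alpha)$ with both lines live. By Step 1 we may choose $\xi$ so that the $\alpha$-line through $(\gamma,\alpha-\xi/(c\bar q))$ is live there. Then the target $(\gamma+\xi/(c\bar p),\alpha-\xi/(c\bar q))$ lies in $\Omega$. Reach it by one move followed by a vertical segment. On the segment both coordinates change by $\min\{\xi/(c\bar p),\xi/(c\bar q)\}\geq2\xi/3$. By the last formula in \eqref{dS}, the total increase of $S$ is at most $\frac23\xi+\frac23\xi-\frac12\cdot\frac23\xi+o(\xi)=\xi+o(\xi)$.
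\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $\kappa=(\sigma-n+\tau)/2$ and $G(v)=F(v)-(n-\tau+\kappa)v$. Then $G(0)=0$ and $G(v)\geq\kappa v-2n\theta$. So the Lipschitz function $\min_{[v,1]}G$ has positive derivative on a subset of $(0,4n\theta/\kappa)$ of positive measure. Choose a generic $v_*$ in this subset. Then $G\geq G(v_*)$ on $[v_*,1]$, and $v_*$ is a Lebesgue point of $F'$ with $F'(v_*)\geq n-\tau+\kappa$. For $v\leq v_*$ the proposition follows from \eqref{frost} and the Lipschitz bounds.

For $v>v_*$ and $\alpha<1$, put
\[
\Lambda(\beta,v)=\int_{v_*}^va(\beta+v-v',v')\,dv',\qquad H=T-\Lambda-\alpha-\tau\beta,\qquad m=q+\partial_\beta\Lambda .
\]
We apply Lemma \ref{transport} with time measured from $v_*$, with $a_0=F'-(n-\ell)$, and with $g,p_0,q_0$ the values of $H,p,q$ at $v=v_*$. Condition (e) holds by the choice of $v_*$. Condition (a) follows from
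\[
\partial_\beta T=1-q+b+p,\qquad\partial_vT=a+1-q-p,\qquad(\partial_v-\partial_\beta)\Lambda=a .
\]
By Lemma \ref{diff}, $m\leq q$, and $m$ is nonincreasing along $\alpha$-lines and at most $q_0$. As the function $q$ of Lemma \ref{transport} we take the positive part of the density of the absolutely continuous part of $m$. This gives (b), and (d) follows from Lemma \ref{local} because $\bar a\geq a_0$.

At $v=v_*$ we have $\bar a>\ell/2$, so $\Psi(\bar a,x)\geq\ell/2+(c-1)x$ for $0\leq x\leq1$. By Lemma \ref{local}, $p_0q_0=0$, and $g'=b-\tau+p_0-q_0$ satisfies (c).

Finally, $g\geq-C\theta$ by \eqref{frost}, $\Lambda\geq F(v)-F(v_*)$, and $E=F(v)-(n-\tau)v+O(\theta)$. The two conclusions of Lemma \ref{transport} give \eqref{T1} and \eqref{T2}.
\end{proof}

\section{Cancellation in weighted incidence counts}\label{canc}

Fix $\theta>0$, small in terms of $n,\tau,\sigma,\sigma'$. Let $\mathcal Q_k$ be the dyadic cubes of side $r_k=2^{-\lfloor(1+\theta)^k\rfloor}$ that meet the projection of $A$ to the variable $u$. At stage $j$ we write $\delta=2^{-j}$ and call $k$ \emph{active} if $\delta\leq r_k\leq\delta^\theta$. There are $O_\theta(1)$ active indices. For $Q\in\mathcal Q_k$ define the metrics
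\[
d_Q(z,z')=\sup_Q|f(\cdot,z)-f(\cdot,z')|+r_k^2|z-z'|
\]
and $\tilde d_Q$, which has $r_{k-1}^2$ in place of $r_k^2$. If $Q'\subsetneq Q$, then $d_{Q'}\leq\tilde d_{Q'}\leq d_Q$. We regard a function of $(Q,z)$ as a function of $(u,z)$, $u\in Q$.

Let $K$ be smooth, even, nonincreasing on $[0,\infty)$, positive exactly on $(-1,1)$, and of integral one. Put $K_j(s)=2^jK(2^js)$. In integrals, kernels are evaluated at $h-f(u,z)$. Let $\mu$ and $\lambda$ be measures of mass at most one, on $A$ and on the $z$-space, with
\begin{equation}\label{meas}
\mu(B(x,r))\leq C_1r^{1+\sigma'},\qquad\lambda(B(z,r))\leq C_1r^{1+\tau}.
\end{equation}

\begin{proposition}\label{cancel}
Given $C_1$, there are $\e\in(0,\theta^2/7)$ and $j_*$, independent of $\mu,\lambda$, with the following property. Let $j\geq j_*$, let $i$ be active, and let $w=w_*\prod_kw_k$, the product being over active $k>i$. Here $w_*:\mathcal Q_i\times\{z\}\to[0,1]$ is Borel and $w_k:\mathcal Q_k\times\{z\}\to(0,1]$. Assume that
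\begin{itemize}
\item[(i)] $\log w_k(Q,\cdot)$ is $\delta^{-1+4\e}$-Lipschitz for $d_Q$;
\item[(ii)] $\iint wK_l\,d\mu\,d\lambda\leq C_1$ for $0\leq l\leq j$;
\item[(iii)] $\int_{u\in Q}wK_j\,d\mu\leq r_k^\sigma$ for all $z$, all active $k$ and all $Q\in\mathcal Q_k$;
\item[(iv)] $\int\sum_{Q\in\mathcal Q_i}w_*(Q,z)\,d\lambda(z)\leq\delta^{-2n\theta}r_i^{-\sigma}$.
\end{itemize}
Then $\big|\iint w\,(K_{j+1}-K_j)\,d\mu\,d\lambda\big|\leq\delta^{\e/2}$.
\end{proposition}

\begin{proof}
Otherwise there are counterexamples along a sequence with $\e\to0$ and with $j$ as large as we like in terms of $\e$. We write $\lessapprox$ for an inequality up to a factor $\delta^{-o(1)}$, which includes $\delta^{-C\e}$. Passing to a subsequence and relabelling, we may assume that the active indices from $i$ on are $i,\dots,N$ and that $r_k=\delta^{v_k+o(1)}$. Then $v_{k+1}=(1+\theta)v_k$ and $v_N\geq1-\theta$. Put $\pi=wK_j\,\mu\times\lambda$. Write $w_{\leq k}$ and $w_{>k}$ for the partial products of $w$, with $w_*$ included in the former.

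\emph{Step 1: a biased piece.} Convolve $K_{j+1}-K_j$ with a smooth compactly supported mollifier of width $\delta^{1-\e}$ whose Fourier transform is $1+O(|\delta^{1-\e}\zeta|^n)$. Since $K_{j+1}-K_j$ has integral zero, the result is $O(\delta^\e K_l)$, where $2^{-l}=O(\delta^{1-\e})$. By (ii) we may subtract it. The remaining kernel $\psi$ is supported in $|s|\lesssim\delta^{1-\e}$, and
\[
|\psi|\lesssim K_j+\delta^\e K_l,\qquad|\widehat\psi(\zeta)|\lessapprox\min\{|\delta\zeta|^n,|\delta\zeta|^{-n-2}\}.
\]

Let $\delta'=\delta^{1-2\e}$ and $D=4n+10$. For $i\leq k<N$, $Q\in\mathcal Q_k$ and $Q'\in\mathcal Q_{k+1}$, define
\begin{align*}
\mathcal A_k(Q',z)&=\delta^D+\int_{u\in Q'}e^{-|h-f(u,z)|/\delta'}w_{>k}(u,z)\,d\mu(x),\\
\mathcal B_k(Q,z)&=\delta^D+\int e^{-d_Q(z,z')/\delta'}w_{\leq k}(Q,z')\,d\lambda(z'),\\
\mathcal X_k(Q',z)&=\delta^D+\int_{u\in Q'}e^{-\tilde d_{Q'}(z,z')/\delta'}\,d\pi(x,z'),\\
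\mathcal Z_k(Q,z)&=\delta^D+\int_{u\in Q}e^{-d_Q(z,z')/\delta'}\,d\pi(x,z').
\end{align*}
Their logarithms are $O(1/\delta')$-Lipschitz in $z$, for $\tilde d_{Q'}$ or $d_Q$ as appropriate. Compose each logarithm with a smooth partition of unity at unit scale, and multiply these partitions. There are $j^{O(1)}$ products, so one of them, $\chi$, satisfies
\begin{equation}\label{bias}
\Big|\iint\chi w\psi\,d\mu\,d\lambda\Big|\geq\delta^{2\e/3},\qquad\text{and hence}\qquad\int\chi\,d\pi\gtrsim\delta^{2\e/3}.
\end{equation}
On the supports of the corresponding factors of $\chi$, the four functions are comparable to constants $\mathsf a_k,\mathsf b_k,\mathsf x_k,\mathsf z_k$. Each function is at least a constant times $\delta$ times the $\pi$-mass of the cell of type $(1,1,1,1)$ at its argument. There are $O(\delta^{-2n-2})$ such cells, so \eqref{bias} forces all four constants to exceed $\delta^{D-1}$. Thus the terms $\delta^D$, and the tails beyond distance $j^2\delta'$, are negligible.

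\emph{Step 2: the high--low inequality between $r_k$ and $r_{k+1}$.} Fix $k$ and put $r=r_k$, $r'=r_{k+1}$, $\rho=r'/r$. For $Q\in\mathcal Q_k$ with center $u_Q$, divide the $z$-space into \emph{boxes} by prescribing
\[
f(u_Q,z),\quad\nabla_uf(u_Q,z),\quad t\qquad\text{to accuracies}\qquad\delta/\rho,\quad\delta/r',\quad\delta^{1+\e}/r^2 .
\]
By \eqref{jet} a box has diameter $O(\delta^{1+\e}/r^2)$. Fix $z_0$ in it. For $z$ in the box and $u\in Q$,
\[
f(u,z)-f(u,z_0)=V_0(z)+M(z)\cdot(u-u_Q)+O(\delta^{1+\e}).
\]
By (ii), dropping the error term in the argument of $\psi$ changes \eqref{bias} by $O(\delta^\e)$ in total.

Split $\chi=\chi_{\leq k}\chi_{>k}$ according to whether a factor depends on a cube of index at most $k$ or not. On $Q$, the function $(\chi w)_{\leq k}$ depends only on $z$. Call $z$ in the box a \emph{witness} for $x$ if $|h-f(u,z)|<C\delta^{1-\e}$. If $u\in Q'\in\mathcal Q_{k+1}$, any two witnesses satisfy $\tilde d_{Q'}(z,z')\lesssim\delta^{1-\e}$, by Taylor's theorem. Let $\varphi(x)$ be the supremum of $(\chi w)_{>k}(u,z)$ over witnesses, or $0$ if there are none. The Lipschitz bounds give
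\[
|(\chi w)_{>k}(u,z)-\varphi(x)|\lesssim\delta^\e w_{>k}(u,z)
\]
for each witness. So replacing $(\chi w)_{>k}$ by $\varphi$ also costs $O(\delta^\e)$.

In each box we now have a bilinear form in $\varphi\mu$ and $(\chi w)_{\leq k}\lambda$. Rescale $u-u_Q$ by $r$, $M$ by $\delta/r'$, and both $V=h-f(u,z_0)$ and $V_0$ by $\delta/\rho$. Lemma \ref{HL} and Cauchy--Schwarz over all $Q$ and all boxes give
\[
1\lessapprox\delta^{-1}\rho^{-n/2}\Big(\sum_{\mathsf X}(\varphi\mu)(\mathsf X)^2\Big)^{1/2}\Big(\sum_{\mathsf Z}((\chi w)_{\leq k}\lambda)(\mathsf Z)^2\Big)^{1/2}.
\]
Within a box, $\mathsf X$ prescribes $Q'$ and prescribes $V$ to accuracy $\delta$, while $\mathsf Z$ prescribes $V_0$ and $M$ to accuracies $\delta$ and $\delta/r$.

A set $\mathsf Z$ with nonzero mass contains a point where $\chi_{\leq k}\neq0$, and has $d_Q$-diameter $O(\delta)$. So its mass is $O(\mathsf b_k)$, and the $d_Q$-ball of radius $j^2\delta'$ about that point carries $\pi$-mass $\gtrsim\mathsf z_k$ over $Q$. These balls overlap $\lessapprox1$ times, so there are $\lessapprox1/\mathsf z_k$ such sets. Likewise, a set $\mathsf X$ with nonzero mass has a witness where $\chi_{>k}\neq0$, so its mass is $O(\mathsf a_k)$. A $\tilde d_{Q'}$-ball of radius $j^2\delta'$ meets $\lessapprox1$ boxes, and contains witnesses for $\lessapprox1$ sets $\mathsf X$ over $Q'$ in each. So there are $\lessapprox1/\mathsf x_k$ such sets. We conclude that
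\begin{equation}\label{spec}
\delta^2\rho^n\,\mathsf x_k\mathsf z_k\lessapprox(\mathsf a_k\mathsf b_k)^2 .
\end{equation}

\emph{Step 3: the profile of the piece.} Normalize $\chi\pi$ and pass to a configuration $\PP\lessapprox\chi\pi$ with a profile $W$. Put $T_k=T(1-v_k,v_k)$ and
\[
T_k'=W(v_{k+1},1,1-v_{k+1},1-2v_k),\qquad T_k''=W(v_{k+1},1,1-v_k,1-2v_k).
\]
Cells of the first two types that meet the support of $\chi$ have $\pi$-mass $O(\mathsf z_k)$ and $O(\mathsf x_k)$. Hence $\delta^{T_k}\lessapprox\mathsf z_k$ and $\delta^{T'_k}\lessapprox\mathsf x_k$.

For each cell of the third type meeting the support, choose $(Q',z)$ in both and form the set
\[
\{x:u\in Q',\ |h-f(u,z)|\leq j^2\delta'\}\times\{z':d_Q(z,z')\leq j^2\delta'\}.
\]
By (i), its mass for $w\,\mu\times\lambda$ is $\gtrsim\mathsf a_k\mathsf b_k$. These sets overlap $\lessapprox1$ times, and their union has mass $\lessapprox\delta$ by (ii). Hence $\delta^{-T_k''}\lessapprox\delta/(\mathsf a_k\mathsf b_k)$. Now \eqref{spec} gives $2T_k''-T_k-T_k'\leq n(v_{k+1}-v_k)$. Submodularity gives $T''_k-T_k\geq F(v_{k+1})-F(v_k)$. Therefore
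\begin{equation}\label{trace}
T_k'-T_k\geq2\big(F(v_{k+1})-F(v_k)\big)-n(v_{k+1}-v_k),\qquad i\leq k<N .
\end{equation}

We also have \eqref{frost} and
\begin{equation}\label{rest}
F(1)-F(v_i)\geq\sigma'-\sigma v_i-2n\theta,\qquad W(1,1,0,0)\leq F(1)+1 .
\end{equation}
Indeed, by (iii) for the first active index, the density of the $z$-marginal of $\PP$ with respect to $\lambda$ is $\lessapprox\delta^{-2n\theta}$. With \eqref{meas}, this gives the first part of \eqref{frost}. The same density is $\gtrapprox1$ outside an event of probability $o(1)$. So (iii) shows that the normalized entropy of the cube in $\mathcal Q_k$, given $z$, is at least $\sigma v_k-o(1)$ for each active $k$. Conditioning on the cell of $z$ instead only increases it, which gives the second part.

Next, take densities with respect to $w_*\lambda$ times counting measure on cubes. By (iv), the pair consisting of $z$ and the cube in $\mathcal Q_i$ has density $\gtrapprox\delta^{2n\theta}r_i^\sigma$ outside an event of probability $o(1)$. By \eqref{meas}, the pair consisting of $z$ and the $\delta$-cube of $u$ has density $\lessapprox\delta^{\sigma'}$. This gives the first part of \eqref{rest}. The second says that the normalized mutual information of the $\delta$-cubes of $x$ and $z$ is at most $1$, which holds because $\PP\lessapprox\delta^{-1}\mu\times\lambda$.

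\emph{Step 4: contradiction.} Note that $T'_k\geq T_{k+1}$, and that $T_N\leq F(1)+1+O(\theta)$ by \eqref{rest}.

Suppose that $T_k'=T_{k+1}$ for all $k$. Summing \eqref{trace} and using \eqref{T1} for $T_i$, we get
\[
F(1)-F(v_i)\leq(n-\tau)(1-v_i)+O(\theta).
\]
Since $n-\tau<\sigma<\sigma'$, this contradicts \eqref{rest} for small $\theta$.

Otherwise let $k$ be the last index with $T'_k>T_{k+1}$. Then $\partial_\gamma W(v_{k+1},1,1-v_{k+1},\gamma)>0$ for a set of $\gamma\in(1-2v_{k+1},1-2v_k)$ of positive measure. By submodularity, $p>0$ at almost all tiles with these values of $\gamma$ and $v<2v_k-v_{k+1}$. So \eqref{T2} and the Lipschitz bounds give
\[
T_{k+1}\geq2F(v_{k+1})+1+\tau-nv_{k+1}-O(\theta).
\]
Summing \eqref{trace} over the later indices yields $T_N\geq2F(1)+1+\tau-n-O(\theta)$. Hence $F(1)\leq n-\tau+O(\theta)$, contradicting \eqref{frost}.
\end{proof}

\section{Pinned $2$-point configuration sets}\label{pin}

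\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\Delta_\Phi^y(A)$ has empty interior for all $y\in B$. By \eqref{exps}, choose a probability measure $\mu$ on $A$ satisfying \eqref{meas} and $I_{1+\sigma'}(\mu)<\infty$. Choose also a $(1+\tau)$-Frostman probability measure $\nu$ on $B$. Let $I$ be a short interval containing a neighborhood of $\Phi(A\times B)$, and let $J$ be a large integer. All constants below are independent of $J$.

\emph{Step 1: the initial stage.} For $\lambda=\nu\times dt|_I$, integration in $t$ and Lemma \ref{L2} give
\begin{equation}\label{init}
\begin{gathered}
\iint K_J\,d\mu\,d\lambda>c_0>0,\qquad\iint K_l\,d\mu\,d\lambda<C_0\quad(0\leq l\leq J),\\
\int\sum_{Q\in\mathcal Q_k}\Big(\int_{u\in Q}K_J\,d\mu\Big)^2d\lambda<C_0r_k^{\sigma'}\qquad(2^{-J}\leq r_k\leq2^{-\theta J}).
\end{gathered}
\end{equation}
For the last bound, note that for each $z$ the inner integral involves $O(1)$ cubes of side $r_k$ in $\R^d$.

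Divide $I$ into many short intervals. In each, let $t(y)$ be the first rational number, in a fixed enumeration, that is not in $\Delta^y_\Phi(A)$. Replace $dt$ on that interval by a point mass of equal weight at $t(y)$. Then restrict the resulting measure to a compact set of almost full measure. The $z$-integrands in \eqref{init} are continuous, so we obtain a measure $\lambda$ that still satisfies \eqref{init}. It also satisfies \eqref{meas}, with a constant $C_1\geq C_0+1$ independent of $J$. For $z$ in its compact support, the graph of $f(\cdot,z)$ misses $A$. Hence
\begin{equation}\label{zero}
\iint K_j\,d\mu\,d\lambda=0\qquad\text{for all large }j .
\end{equation}

\emph{Step 2: the weights.} Take $\e$ from Proposition \ref{cancel}; we may assume $2\theta\leq\sigma'-\sigma$. We define weights $w^j=\prod_kw_k^j$, starting from $w^j_k=1$ for $j\leq J$. At stage $j\geq J$, for active $k$ and $Q\in\mathcal Q_k$, put
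\begin{gather*}
\mathcal H_Q=\Big\{z:\int_{u\in Q}w^j_{>k}K_j\,d\mu>r_k^\sigma\Big\},\\
w_k^{j+1}(Q,z)=w_k^j(Q,z)\exp\Big(-j^2\big(1-\delta^{-1+5\e}d_Q(z,\mathcal H_Q)\big)_+\Big).
\end{gather*}
The other factors are unchanged. The weights decrease with $j$. For large $J$, the weight $w^{j+1}$ satisfies (i) of Proposition \ref{cancel} at stage $j$. It also satisfies (iii), because $w_k^{j+1}\leq e^{-j^2}$ on $\mathcal H_Q$.

Put $m_j=\iint w^jK_j\,d\mu\,d\lambda$. We claim that if $j\geq J$ and $m_l\leq C_1$ for all $l\leq j$, then
\begin{equation}\label{stable}
|m_{j+1}-m_j|\lesssim2^{-j\theta\e/2}.
\end{equation}
For large $J$, induction and \eqref{init} then give $c_0/2\leq m_j\leq C_1$ for all $j\geq J$, contradicting \eqref{zero}.

Under the hypothesis of the claim, (ii) holds at each stage $l\in[J,j]$ for any weight bounded by $w^{l+1}$. Apply Proposition \ref{cancel} with $i$ the first active index and $w_*=w^{j+1}_{\leq i}$. Condition (iv) is trivial, so
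\[
\Big|m_{j+1}-\iint w^{j+1}K_j\,d\mu\,d\lambda\Big|\leq\delta^{\e/2}.
\]
It remains to bound the discarded mass $\iint(w^j-w^{j+1})K_j\,d\mu\,d\lambda$.

\emph{Step 3: the discarded mass.} Fix an active $i$. For $Q\in\mathcal Q_i$, let $w_*(Q,z)=w^j_{\leq i}(Q,z)$ if $d_Q(z,\mathcal H_Q)<\delta^{1-5\e}$, and let $w_*(Q,z)=0$ otherwise. Put
\[
M_l=\iint w_*w^l_{>i}K_l\,d\mu\,d\lambda .
\]
The discarded mass is at most the sum of $M_j$ over the active $i$.

Let $j'=\lfloor(1-6\e)j\rfloor$. If $w_*(Q,z)\neq0$, choose $z'\in\mathcal H_Q$ with $d_Q(z,z')<\delta^{1-5\e}$. For $u\in Q$, the kernel $K_j$ at $(x,z')$ is at most $C\delta^{-6\e}$ times $K_{j'}$ at $(x,z)$. The Lipschitz bound at stage $j'$ gives $w^j_{>i}(u,z')\leq w^{j'}_{>i}(u,z')\leq2w^{j'}_{>i}(u,z)$. Hence, at $z$,
\[
\int_{u\in Q}w^{j'}_{>i}K_{j'}\,d\mu\gtrsim\delta^{6\e}r_i^\sigma .
\]
Multiply by $w_*\leq w^{j'}_{\leq i}$, sum over $Q$ and integrate. Since $m_{j'}\leq C_1$, $r_i\leq\delta^\theta$ and $7\e<\theta^2$, we get
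\begin{equation}\label{sparse}
\int\sum_Qw_*(Q,z)\,d\lambda(z)\leq r_i^{-\sigma-\theta}.
\end{equation}

Let $l_0=\max\{J,\log_2(1/r_i)\}$. At each stage $l$ with $l_0\leq l<j$, the index $i$ is active, $w_*w^{l+1}_{>i}\leq w^{l+1}$, and \eqref{sparse} implies (iv). Proposition \ref{cancel} and $w^{l+1}_{>i}\leq w^l_{>i}$ give $M_{l+1}\leq M_l+2^{-l\e/2}$.

If $2^{-l_0}=r_i$, then \eqref{meas} and \eqref{sparse} give $M_{l_0}\lesssim r_i^{\sigma'-\sigma-\theta}$. Otherwise $l_0=J$, and Cauchy--Schwarz with \eqref{init} and \eqref{sparse} gives $M_{l_0}\lesssim r_i^{(\sigma'-\sigma-\theta)/2}$. In both cases $M_j\lesssim r_i^{\e/2}\leq\delta^{\theta\e/2}$. This proves \eqref{stable} and the theorem.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{dist} and \ref{sph}]
For a norm as in Corollary \ref{dist}, condition \eqref{rot} holds off the diagonal. The second fundamental form of a sphere of radius $t$ with a given normal is $1/t$ times a fixed definite form, so $\ell=d-1$. The exceptional set of pins is Borel. If its dimension exceeded $d+1-\dim_HA$, we could apply Theorem \ref{main} to disjoint compact pieces of it and of $A$, a contradiction. Finally, $d+1-\dim_HA<\dim_HA$.

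For Corollary \ref{sph}, use the Marstrand--Mattila slicing theorem \cite[Chapter 6]{Mat}. It gives hyperplanes $r=r_0+\xi\cdot a$, with $|\xi|$ arbitrarily small, that meet $A$ in sets of dimension at least $\dim_HA-1-\e$. On such a hyperplane $|a-y|-r$ is a small smooth perturbation of the distance function plus a constant, so Theorem \ref{main} applies with $\ell=d-1$.
\end{proof}

\section{Sharpness}\label{ex}

We combine Valtr's lattice example, used in \cite{IS}, with an inversion that turns spheres through a fixed point into hyperplanes.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $Q,Q'$ be disjoint closed cubes with rational vertices and sides parallel to the axes, and let $x_0\in\mathbb Q^d\setminus Q$. After translating and permuting coordinates, we may assume that $x_0=0$ and that $x_d\neq0$ on $Q$. Near $Q$ use the coordinates $(u,h)=(x'/x_d,|x|^2/x_d)$, where $x=(x',x_d)$, and near $Q'$ use $(b,k)=2y$. Then
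\begin{equation}\label{inv}
|x-y|^2-|x_0-y|^2=x_d\,(h-k-b\cdot u).
\end{equation}

Let $\psi\geq0$ be smooth, of integral one, and supported in a tiny interval about $0$. Put $\psi_N(s)=N\sum_{l\in\mathbb Z}\psi(N(s-l))$. For large $R$, let $M=\lceil R^{s_1-1}\rceil$ and $N=\lceil R^{s_2-1}\rceil$, and define
\[
G=\psi_1(MNh-\tfrac12)\prod_{i=1}^n\psi_N(Mu_i),\qquad G'=\psi_1(MNk)\prod_{i=1}^n\psi_M(Nb_i).
\]
If $x\in Q\cap\operatorname{supp}G$ and $y\in Q'\cap\operatorname{supp}G'$, then $MN(h-k-b\cdot u)$ is within $1/4$ of $\frac12+\mathbb Z$. By \eqref{inv}, $|x-y|\neq|x_0-y|$.

The function $G$ has mean one. Its frequencies are $2\pi(M\mathbf k,MNl)$ with $(\mathbf k,l)\in\mathbb Z^n\times\mathbb Z$, and its coefficients decay rapidly outside $|\mathbf k|\lesssim N$, $|l|\lesssim1$. So for a fixed smooth $\varphi$ supported near $Q$ and $1<s<s_1$,
\[
\|\varphi(G-1)\|^2_{H^{(s-d)/2}}\lesssim M^{s-d}N^{s-1}\sim R^{(d-1)(s-s_1)}\longrightarrow0 .
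\]
Here we use that local Sobolev spaces are invariant under changes of coordinates. The same holds for $G'$, with $s_2$ in place of $s_1$.

For (i), fix $Q,Q'$ and smooth probability densities supported in them. Enumerate the points $x_0$. At the $m$th step multiply the two densities by $G$ and $G'$. Take $R$ so large that the masses change by at most $2^{-m-2}$ and the densities change by at most $2^{-m}$ in $H^{(s_1-1/m-d)/2}$ and $H^{(s_2-1/m-d)/2}$, respectively. The limits are nonzero measures with finite $s$-energy for all $s<s_1$ and all $s<s_2$, respectively. Let $A$ and $B$ be their supports. For $y\in B$, the set $\Delta^y(A)$ omits every number $|x_0-y|$. These numbers are dense in $(0,\infty)$, since no sphere centered at $y$ lies in $Q$.

For (ii), take $s_1=s_2=(d+1)/2$, start from one smooth probability density, and enumerate all triples $(Q,Q',x_0)$. At each step multiply by $1+\varphi(G-1)+\varphi'(G'-1)$, where $0\leq\varphi,\varphi'\leq1$ are cutoffs with disjoint supports, equal to one near $Q$ and $Q'$. The support $A$ of the limit has dimension at least $(d+1)/2$. For $y\in A$ and each rational cube $Q\not\ni y$, the compact set $\Delta^y(A\cap Q)$ is nowhere dense. So $\Delta^y(A)$ has empty interior by Baire's theorem. By Corollary \ref{dist}, $\dim_HA=(d+1)/2$.
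\end{proof}

\end{document}
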